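\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title{Local masses of Toda systems and curves in flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\ag}{\mathfrak a}
\newcommand{\ngo}{\mathfrak n}
\newcommand{\cW}{\mathcal W}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Res}{\operatorname{Res}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that the local masses of the Toda system are quantized for every simple Lie algebra, even when the coefficients are only continuous, and we deduce the a priori estimate on closed surfaces. The proofs use moving frames of integral curves in flag varieties. For constant coefficients the masses are given exactly by the Weyl group. We show that this can fail for coefficients tending to a constant in $C^\ell$, for any finite $\ell$.
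\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the concentration of solutions of the Toda system
\begin{equation}\label{toda0}
\Delta u_i+\sum_{j=1}^r k_{ij}h_je^{u_j}=4\pi\gamma_i\delta_0,\qquad i=1,\dots,r,
\end{equation}
in a planar disc. Here $(k_{ij})$ is the Cartan matrix of a complex simple Lie algebra, the $h_j$ are positive functions, and $\gamma_i>-1$. Along a sequence of solutions the measures $h_je^{u_j}$ may develop atoms, called \emph{local masses}. Their possible values govern the compactness of the set of solutions on a closed surface, and with it the degree theory of the system.

For $r=1$ the local masses were found by Li and Shafrir~\cite{LS}, following Brezis and Merle~\cite{BM}, and by Bartolucci and Tarantello~\cite{BT} in the presence of a source. Jost, Lin and Wang~\cite{JLW} treated type $A_2$ without sources. Lin, Wei, Yang and Zhang~\cite{LWYZ} treated rank two with sources. Lin, Yang and Zhong~\cite{LYZ} expressed the masses through the Weyl group, up to integers, in types $A_r$, $B_r$, $C_r$ and $G_2$, and Karmakar, Lin and Nie~\cite{KLN} added $D_4$ and $F_4$. These results for systems assume differentiable coefficients and a bound on the oscillation at the boundary. The problem of extending them to all simple Lie algebras is put forward in~\cite{LYZ,KLNW}. To our knowledge it has remained open for $D_r$ with $r\ge5$, $E_6$, $E_7$ and $E_8$.

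We solve this problem for all types at once. The quantization theorem needs only continuous coefficients and no boundary condition. We then ask whether the integers in the formula for the masses can be removed. They can if the coefficients are constant. They cannot if the coefficients merely converge in $C^\ell$, however large the integer $\ell$ is.

Our approach follows the treatment of curves in generalized flag varieties by Doubrov and Zelenko~\cite{DZ}. They compare an integral curve with a homogeneous curve of the same type by means of a moving frame. They normalize its Maurer--Cartan form degree by degree, in a way that does not depend on the Lie algebra. A solution of~\eqref{toda0} with $h_j=1$ is an integral curve of principal type in the complete flag variety. On a suitable small circle a concentrating solution is close to a homogeneous curve, whose exponent records the local mass. So we compare the frame on that circle with the frame near the origin, and the bubbles in between never have to be classified.

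We use two frames. The holonomy of the unitary frame is stable under perturbation of the coefficients, and it gives the masses up to integers. The normalized frame of~\cite{DZ} gives them exactly, but needs constant coefficients. Both frames are classical in this setting. The zero curvature form of the Toda system is due to Leznov and Saveliev~\cite{LeS}. Its holonomy was used for type $A_2$ in~\cite{JLW}, and monodromy arguments are central in~\cite{LWYZ,LYZ}. For the principal type the normalized frame is the gauge of Drinfeld and Sokolov~\cite{DS}. Its invariants are the $W$-currents of~\cite{BFOFW}, which were applied to entire solutions in~\cite{LWY,KLNW}.

We now fix the notation. Let $\g$ be the simple Lie algebra with Chevalley generators $E_j,F_j,H_j$ and simple roots $\alpha_i$ such that $\alpha_i(H_j)=k_{ij}$. Let $\ag$ be the real span of the $H_j$ and $Q$ their integer span. Let $\cW$ be the Weyl group. Define $\varpi_i\in\ag^*$ and $\rho\in\ag$ by $\varpi_i(H_j)=\delta_{ij}$ and $\alpha_i(\rho)=1$. Recall that $w\rho-\rho\in Q$ for all $w\in\cW$. We regard $u$ and $\gamma$ as $\ag$-valued, with $\alpha_i(u)=u_i$ and $\alpha_i(\gamma)=\gamma_i$, and we put $\mu=\gamma+\rho$. The system becomes
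\begin{equation}\label{toda}
\Delta u+\sum_j h_je^{u_j}H_j=4\pi\gamma\delta_0 .
\end{equation}
We write $B_s$ for the disc $|z|\le s$ and $B$ for $B_1$.

The coefficients $h_j$ are always continuous. Solutions are understood in the sense of distributions, with $e^{u_j}$ locally integrable. We use the following case of~\cite[Theorem~1]{BM}: if $w$ vanishes on the boundary of a disc $\Omega$ of radius at most $1$, then
\begin{equation}\label{bm}
\int_\Omega e^{b|w|}\le 8\pi\qquad\text{whenever}\quad 0<b\,\|\Delta w\|_{L^1(\Omega)}\le2\pi .
\end{equation}
It implies that a solution belongs to $W^{2,p}_{\rm loc}$ away from the origin, for every finite $p$.

The results are stated in Section~\ref{sec:main}. Section~\ref{sec:unit} proves the quantization, and Section~\ref{sec:can} treats constant coefficients. Section~\ref{sec:ex} contains the examples with variable coefficients. The application to closed surfaces is given in Section~\ref{sec:app}, and Section~\ref{sec:disc} discusses sharpness and what is left open.

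\section{Formulation of the main results}\label{sec:main}

\begin{dfn}
A \emph{blow-up sequence} is a sequence $u^n$ of solutions of~\eqref{toda} in neighborhoods of $B$, with a fixed $\gamma$ and with coefficients $h^n_j$, such that:
\begin{enumerate}
\item $h_j^n$ converges uniformly on $B$ to a positive function $h_j$;
\item the measures $\nu_j^n=h_j^ne^{u_j^n}dA$ converge weakly on $B$ to a finite measure $\nu_j$.
\end{enumerate}
Its \emph{local mass} is $\sigma=\sum_j\sigma_jH_j$, where $4\pi\sigma_j=\nu_j(\{0\})$. We allow $\sigma=0$. The sequence has \emph{bounded oscillation} if the oscillations of the $u^n$ on $\partial B$ are bounded.
\end{dfn}

\begin{thm}\label{thm1}
For every simple Lie algebra $\g$ and every blow-up sequence,
\[
\mu-\sigma\in\cW\mu+Q .
\]
That is, there is $w\in\cW$ with $\sigma_i\in\varpi_i(\mu-w\mu)+\Z$ for all $i$. In particular, if $\gamma=0$, then all $\sigma_i$ are integers.
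\end{thm}

Next let $M$ be a closed connected Riemannian surface of area $1$. Let $\mathcal G$ be its Green function, so that $-\Delta_M\mathcal G(\cdot,p)=\delta_p-1$ and $\int_M\mathcal G(\cdot,p)=0$. Fix a finite set $S\subset M$, vectors $\gamma(p)\in\ag$ with $\gamma_i(p)>-1$ for $p\in S$, and positive functions $h_j\in C^1(M)$. Consider the system
\begin{equation}\label{mf}
\Delta_Mu+\sum_j\beta_j\Big(\frac{h_je^{u_j}}{\int_Mh_je^{u_j}}-1\Big)H_j=4\pi\sum_{p\in S}\gamma(p)(\delta_p-1)
\end{equation}
with parameters $\beta_j>0$. Put $\mu(p)=\gamma(p)+\rho$ and define the discrete sets
\[
\Gamma_i=4\pi\Big\{m+\sum_{p\in S}\varpi_i\big(\mu(p)-w_p\mu(p)\big)\ \Big|\ m\in\Z,\ w_p\in\cW\Big\}.
\]

\begin{thm}\label{thm2}
Let $\g$ be any simple Lie algebra, and let each $\beta_i$ range over a compact subset of $(0,\infty)\setminus\Gamma_i$. Then the functions
\[
v=u-\int_Mu+4\pi\sum_{p\in S}\gamma(p)\mathcal G(\cdot,p),
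\]
where $u$ solves~\eqref{mf}, are uniformly bounded on $M$.
\end{thm}

If $S$ is empty, the condition is simply $\beta_i\notin4\pi\Z$ for all $i$. The last two theorems concern the lattice $Q$ in Theorem~\ref{thm1}.

\begin{thm}\label{thm3}
If a blow-up sequence has bounded oscillation and $h_j^n\equiv1$, then $\mu-\sigma\in\cW\mu$.
\end{thm}

\begin{thm}\label{thm4}
For every integer $\ell\ge1$ there are a rank $r$ and a blow-up sequence of type $A_r$ with $\gamma=0$, with bounded oscillation and with smooth coefficients $h^n_j\to1$ in $C^\ell(B)$, such that $\rho-\sigma\notin\cW\rho$. One can take $r=5$ for $\ell=1$ and $r=11$ for $\ell=2$.
\end{thm}

\section{The unitary frame}\label{sec:unit}

\subsection{The connection and its holonomy}
Let $G$ be the simply connected complex group of $\g$. Let $G_c$ be the compact form whose Lie algebra $\g_c$ is generated by $\ii H_j$, $E_j-F_j$ and $\ii(E_j+F_j)$. Give $G_c$ a bi-invariant metric. For $\lambda,\lambda'\in\ag$, let $d(\lambda,\lambda')$ be the distance between the conjugacy classes of $\exp(-2\pi\ii\lambda)$ and $\exp(-2\pi\ii\lambda')$. This is a continuous pseudometric on $\ag$. Since $G_c$ is simply connected,
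\begin{equation}\label{conj}
d(\lambda,\lambda')=0\quad\Longleftrightarrow\quad\lambda\in\cW\lambda'+Q .
\end{equation}

To an $\ag$-valued function $u$ we attach the $\g_c$-valued form $\om=\om_0+\om_1$, where
\begin{equation}\label{om}
\om_0=-\tfrac12(u_z\,dz-u_{\bar z}\,d\bar z),\qquad
\om_1=\tfrac12\sum_je^{u_j/2}(F_j\,dz-E_j\,d\bar z).
\end{equation}
In its curvature $R=d\om+\frac12[\om,\om]$ the terms with $E_j$ and $F_j$ cancel, and
\begin{equation}\label{curv}
R=\tfrac14\Big(\Delta u+\sum_je^{u_j}H_j\Big)\,dz\wedge d\bar z .
\end{equation}
For a solution with $h_j=1$, the form $\om$ is thus locally the Maurer--Cartan form of a frame in $G_c$, away from the origin.

The \emph{holonomy} $g(s)$ along the circle $|z|=s$ is the value at $\vartheta=2\pi$ of the solution of $\partial_\vartheta g=g\,\om(\partial_\vartheta)$, $g|_{\vartheta=0}=1$, where $z=se^{\ii\vartheta}$. We need two standard estimates.

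\begin{lem}\label{lem:hol}
Let $u$ be of class $W^{2,p}$, $p>2$, near the annulus $\eps\le|z|\le s$.
\begin{enumerate}
\item The distance between the conjugacy classes of $g(s)$ and $g(\eps)$ is at most the integral of $|R|$ over the annulus.
\item The distance from $g(s)$ to $\exp\oint_{|z|=s}\om_0$ is at most $\oint_{|z|=s}|\om_1|$.
\end{enumerate}
\end{lem}

\begin{proof}
Approximating $u$ in $W^{2,p}$, we may assume that it is smooth.

(1) A $G_c$-valued gauge transformation, found by integrating along rays, kills the radial component of $\om$. It conjugates the holonomies and preserves $|R|$. In the new gauge
\[
\partial_\vartheta(\partial_sg\cdot g^{-1})=\Ad(g)R(\partial_s,\partial_\vartheta),
\]
and $\Ad(g)$ is an isometry. Integrate in $\vartheta$ and then in $s$.

(2) Let $g_0$ solve the same equation as $g$, with $\om_0$ in place of $\om$. Since $\ag$ is abelian, $g_0$ ends at $\exp\oint\om_0$. The path $gg_0^{-1}$ has velocity $g\,\om_1(\partial_\vartheta)g_0^{-1}$, so its length is $\oint|\om_1|$.
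\end{proof}

\subsection{An inequality for a single solution}
For a solution $u$ of~\eqref{toda} put
\[
\sigma(s)=\frac1{4\pi}\sum_jH_j\int_{B_s}h_je^{u_j},\qquad
L(s)=\sum_j\oint_{|z|=s}e^{u_j/2}\,|dz| .
\]
By the Cauchy--Schwarz inequality, every interval $[t,2t]$ contains a radius $s$ with
\begin{equation}\label{short}
L(s)\le\sqrt{3\pi}\,\sum_j\Big(\int_{B_{2t}\setminus B_t}e^{u_j}\Big)^{1/2}.
\end{equation}

\begin{lem}\label{lem:iso}
There is a constant $C$, depending only on $\g$ and the metric on $G_c$, such that every solution of~\eqref{toda} near $B_s$ satisfies
\[
d\big(\gamma-\sigma(s),\gamma\big)\le C\,L(s)+C\sum_j\int_{B_s}|h_j-1|\,e^{u_j}.
\]
\end{lem}

\begin{proof}
By~\eqref{om} and the divergence theorem,
\[
\oint_{|z|=s}\om_0=-\frac{\ii}{2}\oint_{|z|=s}\frac{\partial u}{\partial|z|}\,|dz|=-2\pi\ii\big(\gamma-\sigma(s)\big).
\]
By~\eqref{curv}, away from the origin $R=\frac14\sum_j(1-h_j)e^{u_j}H_j\,dz\wedge d\bar z$. Apply Lemma~\ref{lem:hol}(2) on the circles of radii $s$ and $\eps$, and Lemma~\ref{lem:hol}(1) between them. This gives
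\[
d\big(\gamma-\sigma(s),\gamma-\sigma(\eps)\big)\le C\,L(s)+C\,L(\eps)+C\sum_j\int_{B_s}|h_j-1|\,e^{u_j}.
\]
The $e^{u_j}$ are integrable. So by~\eqref{short} we can let $\eps\to0$ along radii with $L(\eps)\to0$, and then also $\sigma(\eps)\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}
Adding constants to the $u^n_j$, we may assume that $h_j(0)=1$. For a small $t$, choose a radius $s=s(n,t)\in[t,2t]$ that satisfies~\eqref{short} for $u^n$. We let first $n\to\infty$ and then $t\to0$ in Lemma~\ref{lem:iso}.

The $\nu_j$-measure of $B_{2t}\setminus\{0\}$ tends to $0$ with $t$. Hence in this double limit $L(s)\to0$ and $\sigma(s)\to\sigma$. The last term in Lemma~\ref{lem:iso} is at most a constant times $\sum_j\sup_{B_{2t}}|h_j^n-1|$, so it also tends to $0$. Thus $d(\gamma-\sigma,\gamma)=0$.

By~\eqref{conj}, $\gamma-\sigma\in w\gamma+Q$ for some $w\in\cW$. Since $\rho-w\rho\in Q$, this is the same as $\mu-\sigma\in w\mu+Q$. If $\gamma=0$, it says that $\sigma\in Q$.\qed

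\section{The canonical frame}\label{sec:can}

\subsection{Approximation by a homogeneous curve}
Under a bound on the oscillation, the solution itself approaches a homogeneous model on small circles.

\begin{lem}\label{lem:scale}
Let $u^n$ be a blow-up sequence with bounded oscillation. There are radii $s_n\to0$ with $\nu^n_j(B_{s_n})\to4\pi\sigma_j$ such that the functions $\tilde u^n(z)=u^n(s_nz)+2\rho\log s_n$ satisfy
\[
e^{\tilde u^n_j}\to0,\qquad \tilde u^n_z\to(\gamma-\sigma)/z
\]
locally uniformly on $\C\setminus\{0\}$. If $h_j^n\equiv1$, all derivatives of $\tilde u^n_z$ converge as well.
\end{lem}

\begin{proof}
By a diagonal argument, choose $s_n\to0$ so slowly that $\nu_j^n(B_{ts_n})\to4\pi\sigma_j$ for every fixed $t>0$. The function $\tilde u^n$ solves~\eqref{toda} with coefficients $h_j^n(s_nz)$. Its measures $\tilde\nu_j^n$ have bounded total mass and converge to $4\pi\sigma_j\delta_0$ on compact subsets of $\C$.

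On a small disc whose closure avoids $0$, write $\tilde u_j^n=w+\eta$, where $\eta$ is harmonic and $w$ vanishes on the boundary. By~\eqref{bm}, $e^{|w|}$ is bounded in $L^4$ for large $n$. By the mean value property and Jensen's inequality, $\eta\to-\infty$ locally uniformly. Hence $e^{\tilde u^n_j}\to0$ in $L^4_{\rm loc}(\C\setminus\{0\})$.

Green's formula in $B$ and the bound on the oscillation give, for bounded $z$,
\[
\tilde u^n_z=\frac\gamma z-\frac1{4\pi}\sum_jH_j\int\frac{d\tilde\nu^n_j(\zeta)}{z-\zeta}+O(s_n).
\]
Let $z$ lie in a compact subset of $\C\setminus\{0\}$. The region $|\zeta|>t$ contributes $O(1/t)$ to the integral for large $t$. A compact annulus contributes $o(1)$ by H\"older's inequality. A small disc around $0$ contributes an amount close to $4\pi\sigma_j/z$. This proves the convergence of $\tilde u_z^n$.

The gradients are now locally bounded, so $e^{\tilde u^n_j}\to0$ locally uniformly. The last claim follows from interior elliptic estimates.
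\end{proof}

The lemma applies in particular to a single solution, regarded as a constant sequence with $\sigma=0$.

\subsection{Normalization}
Let $\g=\sum_k\g_k$ be the grading by the eigenvalues of $\ad\rho$, and put $\ngo=\sum_{k>0}\g_k$. The element $x=\frac12\sum_jF_j\in\g_{-1}$ belongs to a principal $\mathfrak{sl}_2$-subalgebra, so $\ad x$ is injective on $\ngo$. For each $k\ge0$ fix a complement $W_k$ to $[x,\g_{k+1}]$ in $\g_k$.

A function $\kappa$ with values in $G$ acts on forms by $\om\mapsto\Ad(\kappa^{-1})\om+\kappa^{-1}d\kappa$. The function $\exp(-u/2)$ takes~\eqref{om} to
\begin{equation}\label{borel}
(x-u_z)\,dz-\tfrac12\sum_je^{u_j}E_j\,d\bar z .
\end{equation}
When this form is flat, it describes a holomorphic integral curve of type $x$ in the complete flag variety.

We normalize it as in~\cite[Sections~3 and~6.1]{DZ}. For $\xi_k$ with values in $\g_k$, $k\ge1$, the transformation $\exp(\xi_k)$ adds $[x,\xi_k]$ to the degree $k-1$ part of the coefficient of $dz$. It does not change lower degrees. So there is a unique $\kappa=\exp(\xi_1)\exp(\xi_2)\cdots$ that takes~\eqref{borel} to
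\[
(x+\Theta)\,dz+\Xi\,d\bar z,\qquad\Theta=\sum_{k\ge0}\Theta_k,\quad\Theta_k\in W_k,\quad\Xi\in\ngo .
\]
Give $\partial_z^mu$ the weight $m$. By induction on $k$, both $\xi_k$ and $\Theta_k$ are universal polynomials in $\partial_zu,\partial^2_zu,\dots$, homogeneous of weights $k$ and $k+1$ respectively. The $\Theta_k$ are the Wilczynski invariants of the parametrized curve.

For the homogeneous model $u=(\lambda-\rho)\log|z|^2$, $\lambda\in\ag$, we get $\Theta_k=\theta_k(\lambda)z^{-k-1}$. This defines a polynomial map $\theta=\sum_k\theta_k$ on $\ag$.

\begin{lem}\label{lem:inv}
\begin{enumerate}
\item If $u$ solves~\eqref{toda} with $h_j\equiv1$, then $\Theta$ is holomorphic away from the origin.
\item If $\theta(\lambda)=\theta(\lambda')$, then $\lambda\in\cW\lambda'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The normalized form is flat, so $\Xi_z-\Theta_{\bar z}+[x+\Theta,\Xi]=0$. Let $k\ge1$, and suppose that the components of $\Xi$ of degree less than $k$ vanish. The degree $k-1$ part of the equation reads $[x,\Xi_k]=\partial_{\bar z}\Theta_{k-1}$. The two sides lie in complementary subspaces, so both vanish, and $\Xi_k=0$. Induction on $k$ finishes the proof.

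(2) Write $z^\rho=\exp(\rho\log z)$ for a local branch of the logarithm. For the model, $\xi_k$ is a constant multiplied by $z^{-k}$. So $\kappa=z^{-\rho}\kappa_0z^{\rho}$ with a constant $\kappa_0\in G$. The transformation $z^{-\rho}$ takes the coefficients of $dz$ before and after the normalization to
\[
\frac{x-\lambda}z\qquad\text{and}\qquad\frac{x-\rho+\theta(\lambda)}z
\]
respectively. Hence these two are conjugate by $\kappa_0$.

If $\theta(\lambda)=\theta(\lambda')$, it follows that $x-\lambda$ and $x-\lambda'$ are conjugate. An invariant polynomial on $\g$ has the same value at $x-\lambda$ and at $-\lambda$, since $\Ad\exp(t\rho)$ contracts $x$ and fixes $\lambda$. By Chevalley's restriction theorem these polynomials separate the $\cW$-orbits in $\ag$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm3}}
Let $I^n_k$ be the mean of $z^{k+1}\Theta_k$ over the circle $|z|=s$, for the solution $u^n$. By Lemma~\ref{lem:inv}(1) it does not depend on $s$. By homogeneity it is also the corresponding mean over the unit circle for the rescaled function $u^n(sz)+2\rho\log s$.

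Fix $n$ and apply Lemma~\ref{lem:scale} to the single solution $u^n$. This gives $I_k^n=\theta_k(\mu)$. Now apply the same lemma to the whole sequence. This gives $I_k^n\to\theta_k(\mu-\sigma)$. Thus $\theta(\mu-\sigma)=\theta(\mu)$, and Lemma~\ref{lem:inv}(2) completes the proof.\qed

\section{Examples}\label{sec:ex}

In this section $\g$ has type $A_r$ and $\gamma=0$. For a tuple $U=(U_1,\dots,U_r)$ we write $(KU)_k=2U_k-U_{k-1}-U_{k+1}$, where $U_0=U_{r+1}=0$. Put $\sigma_0=\sigma_{r+1}=0$ and
\begin{equation}\label{bk}
b_k=\sigma_k-\sigma_{k-1}+k-1,\qquad k=1,\dots,r+1.
\end{equation}
The diagonal matrix $\rho-\sigma$ has the entries $r/2-b_k$. So it lies in $\cW\rho$ if and only if $(b_k)$ is a permutation of $(0,1,\dots,r)$.

\subsection{Solutions from approximate Wronskians}
Call a tuple $y=(y_1,\dots,y_r)$ of holomorphic germs \emph{Wronskian} if there are holomorphic germs $f_1,\dots,f_{r+1}$ with
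\[
\Wr(f_1,\dots,f_k)=y_k\quad(1\le k\le r),\qquad\Wr(f_1,\dots,f_{r+1})=1 .
\]
Tuples of polynomials of this kind appear in the work of Mukhin and Varchenko~\cite{MV}. We need the property only up to a finite order.

\begin{dfn}
A tuple $y$ of non-zero polynomials is \emph{$\ell$-admissible} if at each zero $p$ of $y_1\cdots y_r$ there is a Wronskian tuple $\tilde y$ with $y_k/\tilde y_k=1+O((z-p)^{\ell+1})$ for all $k$.
\end{dfn}

Rescaling the $f_i$ shows that this property is preserved by multiplying the $y_k$ by non-zero constants, and by dilations of $z$.

\begin{lem}\label{lem:glue}
Let $y$ be $\ell$-admissible, $\ell\ge0$. Then there is a blow-up sequence with bounded oscillation, with smooth coefficients $h_k^n\to1$ in $C^\ell(B)$, and with $\sigma_k=\deg y_k$.
\end{lem}

\begin{proof}
Suppose first that all zeros lie in the interior of $B$. We work on a closed disc slightly larger than $B$, and we put $Y_k=\log|y_k|^2$.

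Near a zero $p$, take $\tilde y$ and the $f_i$ as above. The function $\varphi_k=\log|y_k/\tilde y_k|^2$ is harmonic and vanishes at $p$ to order at least $\ell+1$. For $\eps>0$ put
\[
D_k=\sum_{i_1<\dots<i_k}\eps^{\,i_1+\dots+i_k-k(k+1)/2}\,|\Wr(f_{i_1},\dots,f_{i_k})|^2 .
\]
Then $D_k>0$ and $D_k=|\tilde y_k|^2+O(\eps)$ with all derivatives. The infinitesimal Pl\"ucker formulas for the curve with coordinates $\eps^{i/2}f_i$ read
\begin{equation}\label{pl}
\Delta\log D_k=4\eps\exp\big(-(K\log D)_k\big).
\end{equation}

Take disjoint discs of a small radius $t$ around the zeros. In each of them take cut-off functions $\chi$ and $\psi$ of scale $t$, with $\chi=1$ near the center and $\psi=1$ on the support of $\chi$. In the next formulas, a term multiplied by $\chi$ or $\psi$ is defined by the data of the relevant disc and is extended by zero. Put
\begin{align*}
\eta_k&=\psi\,(K\varphi)_k,\\
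V_k&=Y_k+\chi\,(\log D_k-\log|\tilde y_k|^2),\\
m_k&=\chi\,\Delta\log D_k+4\eps(1-\chi)\exp\big(\eta_k-(KY)_k\big).
\end{align*}
These functions are smooth, $m_k>0$, and $\|\eta_k\|_{C^\ell}=O(t)$.

Fix $t$ and let $\eps\to0$. Near a zero we have $V_k=\log D_k+\varphi_k$, and hence $m_k=\Delta V_k$. Outside these neighborhoods, $m_k$ and $\Delta V_k$ are $O(\eps)$ with all derivatives. Therefore the solution $P_k$ of the Dirichlet problem for $\Delta P_k=m_k-\Delta V_k$, with zero boundary values, is $O(\eps)$ with all derivatives. Define
\[
u_k=\log4\eps-\big(K(V+P)\big)_k,\qquad h_k=m_ke^{-u_k}.
\]
Then $\Delta u_k=-(Km)_k$, so $u$ solves~\eqref{toda0} with the coefficients $h_k$ and $\gamma=0$.

Near a zero, \eqref{pl} gives $h_k=\exp(\eta_k+(KP)_k)$. Away from the zeros, $V\to Y$ and $m_k/4\eps\to\exp(\eta_k-(KY)_k)$ with all derivatives; here we use $\eta-KY=-K\log|\tilde y|^2$ on the support of $\chi$. Thus $h_k\to e^{\eta_k}$ in $C^\infty(B)$. Moreover $V_k\to Y_k$ in $L^1$. So $m_k\,dA$ converges to $\Delta Y_k$, which is $4\pi$ times the divisor of $y_k$. On $\partial B$ we have $u=\log4\eps-KY+o(1)$.

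Now apply this construction to the tuples $y(nz)$. Their zeros tend to $0$, and the oscillation of $\log|y_k(nz)|$ on $\partial B$ tends to $0$. For each large $n$, choose first $t$ and then $\eps$ small enough. This gives the required sequence.
\end{proof}

\subsection{An admissible family}
Fix integers $N\ge\ell+1\ge2$ and $q\ge2$. Let $T=\{a_2,\dots,a_q\}$ be a set of $q-1$ distinct positive integers such that
\begin{equation}\label{pte}
\sum_{i=2}^qa_i^m=\sum_{i=1}^{q-1}(Ni)^m,\qquad m=1,\dots,\ell .
\end{equation}
Put $r=\max T$. The case $m=1$ of~\eqref{pte} gives $r\ge Nq/2\ge q$. Put $a_1=0$, and complete $(a_1,\dots,a_q)$ to a permutation $(a_1,\dots,a_{r+1})$ of $(0,\dots,r)$. Define
\begin{equation}\label{yk}
y_k=z^{e_k}(z^N-1)^{\max(q-k,0)},\qquad e_k=a_1+\dots+a_k-\frac{k(k-1)}2,
\end{equation}
for $1\le k\le r+1$. Then $e_k\ge0$ and $y_{r+1}=1$.

\begin{lem}\label{lem:adm}
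The tuple $(y_1,\dots,y_r)$ is $\ell$-admissible.
\end{lem}

\begin{proof}
At the origin, $y_k=\pm z^{e_k}(1+O(z^N))$. The Wronskian of $z^{a_1},\dots,z^{a_k}$ is a non-zero multiple of $z^{e_k}$. This gives the required condition, because $N\ge\ell+1$.

Now let $p^N=1$. Put
\[
f_1=(z^N-1)^{q-1},\qquad g_i=z^{a_i-1}(z^N-1)^{-q}\quad(2\le i\le q).
\]
For $k\le q$ we have $f_1^k\Wr(g_2,\dots,g_k)=c_ky_k$ with constants $c_k\ne0$. In view of the identity
\begin{equation}\label{red}
\Wr(f_1,\dots,f_k)=f_1^k\Wr\big((f_2/f_1)',\dots,(f_k/f_1)'\big),
\end{equation}
we would like to take $f_i=f_1\int g_i$. The residues of the $g_i$ at $p$ prevent this, so we remove them and estimate the error.

For $g$ in the span of the $g_i$, put
\[
\hat g=(z-p)^qg,\qquad g^\circ=g-\frac{\Res_pg}{z-p},\qquad \hat g^\circ=(z-p)^qg^\circ .
\]
We claim that
\begin{equation}\label{ord}
\ord_p(\hat g^\circ-\hat g)\ge\ord_p\hat g+\ell+1 .
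\end{equation}
The difference on the left is a constant multiple of $(z-p)^{q-1}$. So it suffices to show that $\Res_pg=0$ whenever $\ord_p\hat g\ge q-1-\ell$.

In the coordinate $\zeta=z^N$ we have
\[
g\,dz=\sum_{i=2}^qA_i\zeta^{t_i}\,\frac{d\zeta}{(\zeta-1)^q},\qquad t_i=\frac{a_i}N-1,
\]
with some constants $A_i$. The assumption on the order means that $\sum_iA_i\Pi(t_i)=0$ for every polynomial $\Pi$ of degree at most $q-2-\ell$. By~\eqref{pte} and Newton's identities, one such polynomial is
\[
\Pi(t)=\prod_{m=0}^{q-2}(t-m)-\prod_{i=2}^q(t-t_i).
\]
For this $\Pi$ we have $\sum_iA_i\Pi(t_i)=(q-1)!\sum_iA_i\binom{t_i}{q-1}=(q-1)!\Res_pg$. This proves~\eqref{ord}.

The Wronskian of $\hat g_2,\dots,\hat g_k$ does not vanish at $p$. So their span has a basis with the orders $0,\dots,k-2$ at $p$. A Wronskian of $k-1$ functions has order at least the sum of their orders minus $(k-1)(k-2)/2$. Applying~\eqref{ord} to this basis and expanding by multilinearity, we get
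\[
\Wr(g^\circ_2,\dots,g^\circ_k)=\Wr(g_2,\dots,g_k)\,\big(1+O((z-p)^{\ell+1})\big).
\]

For $2\le i\le q$ put $f_i=f_1\int g_i^\circ$. This function is holomorphic at $p$, since the primitive has a pole of order at most $q-1$. By~\eqref{red},
\[
\Wr(f_1,\dots,f_k)=c_ky_k\,\big(1+O((z-p)^{\ell+1})\big),\qquad k\le q .
\]
Rescale the $f_i$ to remove the $c_k$. The functions $y_q,\dots,y_{r+1}$ do not vanish at $p$. So for $k=q+1,\dots,r+1$ in turn, $\Wr(f_1,\dots,f_k)=y_k$ is a non-singular linear differential equation for $f_k$, and it has a holomorphic solution.
\end{proof}

\subsection{Proof of Theorem~\ref{thm4}}
By Lemmas~\ref{lem:glue} and~\ref{lem:adm}, the degrees of the polynomials~\eqref{yk} form a local mass. Formula~\eqref{bk} gives
\[
b_1=N(q-1),\qquad b_k=a_k-N\quad(2\le k\le q),\qquad b_k=a_k\quad(k>q).
\]
Put $\tau(t)=\sum_{a\in T}t^a$. The $b_k$ are a permutation of the $a_k$ if and only if $t^{N(q-1)}+t^{-N}\tau(t)=1+\tau(t)$. This equation has the single solution $\tau(t)=t^N+t^{2N}+\dots+t^{(q-1)N}$. So it remains to find a solution of~\eqref{pte} other than $T_0=\{N,2N,\dots,(q-1)N\}$.

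We use a variant of Prouhet's classical construction. Write
\[
\prod_{j=0}^{\ell}\big(1+t^{3^j}\big)=\sum_{c\in\mathcal C}t^c .
\]
This polynomial has a zero of order $\ell+1$ at $t=-1$. So the even and the odd elements of $\mathcal C$ have equal power sums of degrees $0,\dots,\ell$. Take $N=2(\ell+1)$ and a large $q$. Remove from $T_0$ the numbers $N(c+2)/2$ with $c\in\mathcal C$ even, and add those with $c\in\mathcal C$ odd. The added numbers are not multiples of $N$, so the resulting set $T$ is as required.

For $\ell=2$ we can instead take $N=3$, $q=5$ and $T=\{2,8,9,11\}$, which gives $r=11$. For $\ell=1$ we can take $N=2$, $q=3$ and $T=\{1,5\}$, which gives $r=5$.\qed

\begin{rem}
In the last case $y=\big((z^2-1)^2,\,z^2-1,\,z^3,\,z^2,\,z\big)$. The local masses are $(4,2,3,2,1)$, and $(b_k)=(4,-1,3,2,3,4)$.
\end{rem}

\section{A priori estimates on closed surfaces}\label{sec:app}

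The passage from local masses to compactness follows the known scheme of~\cite{BaM,LYZ}. We include it because the statement is needed for all types. Fix a $\cW$-invariant inner product on $\ag$. Then $(H_j,\lambda)=d_j\alpha_j(\lambda)$ with constants $d_j>0$.

\begin{lem}\label{lem:poh}
Let a blow-up sequence have bounded oscillation, and let its coefficients be bounded in $C^1(B)$. Then $|\mu-\sigma|=|\mu|$. If $\sigma\ne0$, then $\alpha_i(\mu-\sigma)<0$ for some $i$.
\end{lem}

\begin{proof}
For a solution $u$, with $s=|z|$, put
\[
J(s)=s\oint_{|z|=s}\Big(|\partial_su|^2-\tfrac12|\nabla u|^2+\sum_jd_jh_je^{u_j}\Big)|dz| .
\]
Pairing~\eqref{toda} with $s\,\partial_su$ gives the Pohozaev identity
\[
J(s)-J(\eps)=\sum_jd_j\int_{B_s\setminus B_\eps}\big(2h_j+|z|\,\partial_{|z|}h_j\big)e^{u_j}.
\]
By Lemma~\ref{lem:scale} for a single solution, $J(\eps)\to4\pi|\gamma|^2$ along some sequence $\eps\to0$. By the same lemma for the sequence $u^n$, we have $J(s_n)\to4\pi|\gamma-\sigma|^2$. Hence
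\[
|\gamma-\sigma|^2-|\gamma|^2=2\sum_jd_j\sigma_j=2(\rho,\sigma),
\]
that is, $|\sigma|^2=2(\mu,\sigma)$. This is the first claim. If $\sigma\neq0$, then
\[
\sum_jd_j\sigma_j\,\alpha_j(\mu-\sigma)=(\sigma,\mu-\sigma)=-\tfrac12|\sigma|^2<0 .
\]
Since all $\sigma_j\ge0$, the second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $u^n$ be solutions with parameters $\beta^n\to\beta$, where $\beta_i>0$ and $\beta_i\notin\Gamma_i$ for all $i$. It suffices to find a subsequence along which $v^n$ is bounded.

Add constants so that $\nu_j^n=h_je^{u_j^n}dA$ has total mass $\beta^n_j$. By Jensen's inequality, $c_j^n=\int_Mu^n_j$ is bounded above. Passing to a subsequence, assume that $\nu_j^n\to\nu_j$ weakly. We have
\[
v^n=\sum_jH_j\int_M\mathcal G(\cdot,p)\,d\nu_j^n(p),\qquad e^{u^n_j}=e^{c^n_j}\,\omega_j\,e^{v^n_j},
\]
where the fixed weight $\omega_j$ lies in $L^a$ for some $a>1$, because $\gamma_j(p)>-1$. In particular $v^n$ is bounded in $L^1$.

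Let $Z$ be the set of atoms of $\sum_j\nu_j$. Near a point outside $Z$, inequality~\eqref{bm} bounds $e^{|v^n_j|}$ in $L^b$, with $b$ as large as we wish on a small enough disc. So the densities $h_je^{u^n_j}$ are locally bounded in $L^{a'}$ on $M\setminus Z$ for some $a'>1$. Hence $v^n$ is locally bounded there in $W^{2,a'}$, and a subsequence converges locally uniformly on $M\setminus Z$. If $Z$ is empty, we are done.

Suppose that $Z$ is not empty. In an isothermal coordinate centered at any point, the constant terms of~\eqref{mf} are removed by subtracting a smooth function from $u^n$. This gives a blow-up sequence with the same measures and with coefficients converging in $C^1$. By Theorem~\ref{thm1}, the atoms outside $S$ have masses in $4\pi\Z$. So $Z$ is finite, and on small discs these blow-up sequences have bounded oscillation.

Take $p\in Z$, and put $\gamma=\gamma(p)$ if $p\in S$ and $\gamma=0$ otherwise. Let $\sigma$ be the local mass at $p$. By Lemma~\ref{lem:poh} there is an $i$ with $\alpha_i(\gamma-\sigma)<-1$.

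We claim that $c_i^n\to-\infty$. Otherwise a subsequence of $u_i^n$ converges in $L^1$ to a function $u_i$, and $e^{u_i}$ is integrable by Fatou's lemma. The measure $\Delta u_i$ has the atom $4\pi\alpha_i(\gamma-\sigma)$ at $p$. So the mean of $u_i$ over the circle of radius $s$ around $p$ is $(2\alpha_i(\gamma-\sigma)+o(1))\log s$. By Jensen's inequality $e^{u_i}$ is then not integrable, which is a contradiction.

It follows that $\nu_i$ is supported on $Z$, and so $\beta_i$ is the sum of its atoms. By Theorem~\ref{thm1}, $\beta_i\in\Gamma_i$, contrary to the assumption.
\end{proof}

\section{Sharpness and discussion}\label{sec:disc}

\subsection{Continuous coefficients}
In type $A_r$ with $\gamma=0$, Theorem~\ref{thm1} gives the exact set of local masses. Indeed, take polynomials $y_k$ whose product has only simple zeros. At a zero $p$ of $y_k$, use the powers $1,z-p,\dots,(z-p)^r$ with the exponents $k-1$ and $k$ exchanged. They show that $y$ is $0$-admissible. By Lemma~\ref{lem:glue}, every tuple of non-negative integers occurs as $(\sigma_1,\dots,\sigma_r)$, even with bounded oscillation.

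\subsection{The smallest rank}
For $\ell=1$ the rank $5$ in Theorem~\ref{thm4} cannot be lowered. By Theorem~\ref{thm1} and Lemma~\ref{lem:poh}, the numbers~\eqref{bk} are integers with the same sum and the same sum of squares as $0,1,\dots,r$. For $r\le4$, inspection shows that this forces them to be a permutation of $0,1,\dots,r$.

\subsection{Fixed smooth coefficients}
In Theorem~\ref{thm4} the coefficients depend on $n$, and the rank grows with $\ell$. We do not decide whether $\mu-\sigma\in\cW\mu$ holds for all sequences with bounded oscillation and fixed $C^\infty$ coefficients. Theorem~\ref{thm3} shows that it does when the $\log h_j$ are harmonic, since they can then be absorbed into the $u_j$. Theorem~\ref{thm4} shows that no finite number of derivatives of the coefficients suffices for all ranks. Theorems~\ref{thm1} and~\ref{thm2} do not depend on this question.

\begin{thebibliography}{99}

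\bibitem{BFOFW} J.~Balog, L.~Feh\'er, L.~O'Raifeartaigh, P.~Forg\'acs, A.~Wipf, \emph{Toda theory and $W$-algebra from a gauged WZNW point of view}, Ann. Physics \textbf{203} (1990), 76--136.

\bibitem{BT} D.~Bartolucci, G.~Tarantello, \emph{Liouville type equations with singular data and their applications to periodic multivortices for the electroweak theory}, Comm. Math. Phys. \textbf{229} (2002), 3--47.

\bibitem{BaM} L.~Battaglia, G.~Mancini, \emph{A note on compactness properties of the singular Toda system}, Rend. Lincei Mat. Appl. \textbf{26} (2015), 299--307.

\bibitem{BM} H.~Brezis, F.~Merle, \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations \textbf{16} (1991), 1223--1253.

\bibitem{DZ} B.~Doubrov, I.~Zelenko, \emph{Geometry of curves in generalized flag varieties}, Transform. Groups \textbf{18} (2013), 361--383.

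\bibitem{DS} V.~Drinfeld, V.~Sokolov, \emph{Lie algebras and equations of Korteweg--de Vries type}, J. Soviet Math. \textbf{30} (1985), 1975--2036.

\bibitem{JLW} J.~Jost, C.-S.~Lin, G.~Wang, \emph{Analytic aspects of the Toda system. II. Bubbling behavior and existence of solutions}, Comm. Pure Appl. Math. \textbf{59} (2006), 526--558.

\bibitem{KLN} D.~Karmakar, C.-S.~Lin, Z.~Nie, \emph{A priori estimates for $D_4$ and $F_4$ Toda systems}, J. Funct. Anal. (2020).

\bibitem{KLNW} D.~Karmakar, C.-S.~Lin, Z.~Nie, J.~Wei, \emph{Total masses of solutions to general Toda systems with singular sources}, Adv. Math. (2020).

\bibitem{LeS} A.~Leznov, M.~Saveliev, \emph{Group-theoretical methods for integration of nonlinear dynamical systems}, Birkh\"auser, Basel, 1992.

\bibitem{LS} Y.~Y.~Li, I.~Shafrir, \emph{Blow-up analysis for solutions of $-\Delta u=Ve^u$ in dimension two}, Indiana Univ. Math. J. \textbf{43} (1994), 1255--1270.

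\bibitem{LWYZ} C.-S.~Lin, J.~Wei, W.~Yang, L.~Zhang, \emph{On rank-2 Toda systems with arbitrary singularities: local mass and new estimates}, Anal. PDE \textbf{11} (2018), 873--898.

\bibitem{LWY} C.-S.~Lin, J.~Wei, D.~Ye, \emph{Classification and nondegeneracy of $SU(n+1)$ Toda system with singular sources}, Invent. Math. \textbf{190} (2012), 169--207.

\bibitem{LYZ} C.-S.~Lin, W.~Yang, X.~Zhong, \emph{A priori estimates of Toda systems, I: the Lie algebras of $A_n$, $B_n$, $C_n$ and $G_2$}, J. Differential Geom. \textbf{114} (2020), 337--391.

\bibitem{MV} E.~Mukhin, A.~Varchenko, \emph{Critical points of master functions and flag varieties}, Commun. Contemp. Math. \textbf{6} (2004), 111--163.

\end{thebibliography}

\end{document}
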